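\documentclass[12pt,oneside]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\DDD}{{\mathcal D}}
\newcommand{\AAA}{{\mathcal A}}
\newcommand{\NNN}{{\mathcal N}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Mov}{\operatorname{Mov}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\up}[1]{\left\lceil #1\right\rceil}
\newcommand{\down}[1]{\left\lfloor #1\right\rfloor}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{problem}[subsection]{Problem}
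\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\title{On dynamical degrees of polynomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The dynamical degrees of all dominant polynomial self-maps of $\CC^3$,
of unrestricted degree, are shown to form a well-ordered set. The same
holds for endomorphisms of affine threefolds and, in each dimension, for
endomorphisms of affine varieties that preserve no fibration.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the order structure of the set of
dynamical degrees in a given dimension. For positivity of divisors and
vanishing theorems we refer to \cite{La}.

Let $f$ be a dominant rational self-map of an irreducible complex variety
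$X$ of dimension $n$, and let $H$ be a nef and big divisor on a projective
model of $X$. The \textit{dynamical degrees} of $f$ are
\[
\lambda_p(f)=\lim_{m\to\infty}
\bigl((f^{m*}H)^p\cdot H^{n-p}\bigr)^{1/m},\qquad 0\le p\le n.
\]
They depend neither on $H$ nor on the model \cite{DS}, \cite{Da}.
The map $f$ is \textit{primitive} if it preserves no fibration, that is,
if $\CC(X)$ has no $f^*$-stable subfield $F\supset\CC$ of transcendence
degree strictly between $0$ and $n$. Consider the sets
\[
\AAA_n^{\mathrm{pr}}\subset\AAA_n\subset\DDD_n\subset[1,\infty).
\]
Here $\DDD_n$ consists of all the numbers $\lambda_p(f)$ with $\dim X=n$.
For $\AAA_n$ we take only endomorphisms of affine varieties, and for
$\AAA_n^{\mathrm{pr}}$ only the primitive ones among them. Neither the
variety nor the degree of the map is fixed.

\begin{problem}
\label{prob}
Is $\DDD_n$ well ordered? Is this true at least for $\AAA_n$, or for the
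dynamical degrees of polynomial self-maps of $\CC^n$?
\end{problem}

Blanc and Cantat \cite{BC} proved that the dynamical degrees of
birational maps of surfaces form a well-ordered set. The elements of
$\AAA_2$ are algebraic integers of degree at most two \cite{FJ},
\cite{Ab}. In any dimension, Xie's semicontinuity theorem \cite{X2} gives
a positive answer for maps of \emph{bounded} degree.

Polynomial automorphisms of $\CC^3$ have algebraic dynamical degrees
\cite{DF}, but for a non-invertible polynomial map of $\CC^3$ the number
$\lambda_2$ can be transcendental \cite{Tr}; see also \cite{BDJ}.
We settle the affine case of Problem~\ref{prob} in dimension three, and
for primitive maps in all dimensions:

\begin{theorem}
\label{main}
\begin{enumerate}
\item
The set $\AAA_3$ is well ordered. In particular, so is the set of
dynamical degrees of all dominant polynomial self-maps of $\CC^3$.
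\item
The set $\AAA_n^{\mathrm{pr}}$ is well ordered for every $n$.
\end{enumerate}
\end{theorem}

The set $\AAA_3$ is not discrete. We do not treat imprimitive maps for
$n\ge4$; that case contains the whole of Problem~\ref{prob} in dimension
$n-1$. See Remark~\ref{cone} for both points.

Call a non-constant $\varphi\in\CC(X)$ a \textit{Laurent function} for $f$
if all the functions $\varphi\circ f^m$, $m\ge0$, are regular on one and
the same dense open subset of $X$. Every endomorphism of an affine variety
has Laurent functions, and so does every recurrence with the Laurent
property of \cite{FZ}. Our proof of Theorem~\ref{main} applies to all maps
that have one. Its main step is the following alternative.

\begin{proposition}
\label{main1}
Let $f$ be a dominant rational self-map of a variety of dimension $n\ge2$
which has a Laurent function. Then at least one of the following holds:
\begin{enumerate}
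\item
$f$ preserves a fibration;
\item
$f$ is birationally conjugate to a self-map of a subvariety of some
$\PP^r$ whose graph has degree at most
\[
(10n^2)^n\bigl(4\lambda_1(f)\bigr)^{n^2}
\]
in the Segre embedding of $\PP^r\times\PP^r$.
\end{enumerate}
\end{proposition}

In dimension two, bounds of this kind are due to Friedland and Milnor
\cite{FM} for polynomial automorphisms and to Blanc and Cantat \cite{BC}
for Cremona transformations. To prove Proposition~\ref{main1} we construct
an adjoint divisor $K+D+tL$ which $f^*$ expands by a bounded factor.
Primitivity forces its volume to be comparable with the $n$th power of its
Seshadri constant. The coefficients of $tL$ are not under control, but $L$
is supported on the reduced boundary $D$, which absorbs the error made in
rounding them up.

\section{Preliminary results}
\subsection*{Notation}
Let $K$ be a function field of dimension $n$ over an algebraically closed
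field $k$ of characteristic zero. A \textit{model} is a smooth projective
variety with function field $K$. A \textit{b-divisor} is a $\QQ$-valued
function $B$ on the set of divisorial valuations $v=\ord_E$ of $K/k$ which
is non-zero on only finitely many prime divisors of each model. A
$\QQ$-divisor on a model is identified with the b-divisor formed by its
pull-backs. Such b-divisors are called \textit{Cartier}; nefness, bigness
and intersection numbers make sense for them. Put
\[
H^0(B)=\{\psi\in K^*\mid \dv\psi+B\ge0\}\cup\{0\}.
\]
This space has finite dimension. We write $B\preceq B'$ if
$H^0(q(B'-B))\ne0$ for some integer $q\ge1$.

The \textit{moving part} of a finite-dimensional space $0\ne V\subset K$
is the b-divisor $\Mov V\colon v\mapsto\max_{0\ne\psi\in V}(-v(\psi))$.
It is a base point free divisor on some model, and $\Mov H^0(B)\le B$.
The space $V$ is \textit{birational} if the ratios of its elements
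generate $K$.

A \textit{twisted map} $f$ is given by a field endomorphism $\sigma$ of
$K$ with $\sigma(k)=k$; see \cite{AX}. Dominant rational self-maps are the
case $k=\CC$, $\sigma|_k=\mathrm{id}$, and only these are meant when the
word ``twisted'' is absent. For a divisorial valuation $v$ we have
$v\circ\sigma=e\,w$, where $w$ is divisorial and $e$ is a positive integer.
Put $(f^*B)(v)=eB(w)$. The operator $f^*$ preserves $\preceq$, nefness and
bigness, and it multiplies intersection numbers by $\delta=[K:\sigma K]$.
Dynamical degrees are defined as before.

Fix a rational $n$-form $\omega\ne0$ and let $\bK$ be its b-divisor. Then
$\bK\ge K_W$ for every model $W$. In the above notation, the Hurwitz
formula reads
\begin{equation}
\label{hurwitz}
\ord_v(f^*\omega)+1=e\,(\ord_w\omega+1).
\end{equation}
In particular, $f^*\bK\preceq\bK$.

Let $V$ be birational, let $X\subset\PP^r$ be the variety it defines, and
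put $G=\Mov V$. Then $f$ gives a dominant $k$-rational map
$X\dashrightarrow X^\sigma$, where $X^\sigma$ is obtained by applying
$\sigma$ to the equations of $X$. Its graph has degree $(G+f^*G)^n$. We
call $f$ \textit{$d$-bounded} if this number is at most $d$ for some $V$.

A \textit{family of dominant maps} is a rational map between two smooth
projective families with geometrically connected fibers, over a common
base, which is defined on a dense open subset of every fiber and is
dominant there. We use the following two results.

\begin{theorem}[\cite{X2}]
\label{xie}
For a family $(f_s)_{s\in S}$ of dominant self-maps over a variety $S$,
the functions $s\mapsto\lambda_p(f_s)$ are lower semicontinuous in the
Zariski topology.
\end{theorem}

\begin{theorem}[\cite{DN}; see also \cite{Da}, \cite{AX}]
\label{product}
Let $f$ be a dominant rational self-map and let $F\supset\CC$ be a
$\sigma$-stable subfield which is algebraically closed in $K$. Let $g$ be
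the map given by $\sigma|_F$, and let $h$ be the twisted map of
$K\otimes_F\overline F$ over $\overline F$ obtained by extending
$\sigma|_F$ to $\overline F$. Then
\[
\lambda_p(f)=\max_{i+j=p}\lambda_i(g)\lambda_j(h).
\]
\end{theorem}

The numbers $\lambda_j(h)$ are the relative dynamical degrees of
\cite{DN}.

\begin{lemma}
\label{average}
Let $f$ be a twisted map, $H$ a nef and big Cartier b-divisor, and
$\Lambda>\lambda_1(f)$ an integer. For $N\gg0$ the nef and big b-divisor
$L=\sum_{j=0}^{N-1}\Lambda^{-j}f^{j*}H$ satisfies $f^*L\preceq\Lambda L$.
\end{lemma}

\begin{proof}
For $N\gg0$ we have $\Lambda^NH^n>n\,(f^{N*}H\cdot H^{n-1})$. By Siu's
inequality \cite[Th.~2.2.15]{La}, $f^{N*}H\preceq\Lambda^NH$. It remains
to note that $f^*L=\Lambda(L-H+\Lambda^{-N}f^{N*}H)$.
\end{proof}

The next lemma is standard.

\begin{lemma}
\label{adjoint}
Let $A$ be a nef $\QQ$-divisor on a model $W$ whose Seshadri constant is
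at least $\tau>2n$ at all points of a dense open set.
\begin{enumerate}
\item
If $k=\CC$, then $K_W+A$ is big.
\item
If the fractional part of $A$ has simple normal crossing support, then
$H^0(K_W+\up{A})$ is birational. Its non-zero elements $\psi$ satisfy
\[
v(\psi)+\bK(v)+\up{A(v)}\ge0\quad\text{for every divisorial $v$.}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $A$ is big, since $A^n\ge\tau^n$.

(i) It suffices to show that $K_W+cA$ is pseudo-effective for
$c=2n/\tau<1$. If it is not, then by \cite{BDPP} $W$ is covered by curves
$C$ with $(K_W+cA)\cdot C<0$. By the Miyaoka--Mori theorem
\cite[Th.~II.5.8]{Ko}, a general point lies on a rational curve $\Gamma$
with
\[
A\cdot\Gamma\le2n\,\frac{A\cdot C}{-K_W\cdot C}<\tau,
\]
which is impossible.

(ii) Blow up two distinct points of the given open set outside the support
of $A$, and let $E_1$, $E_2$ be the exceptional divisors. The divisors
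$\frac12A-nE_i$ are nef and big, hence so is their sum. By
Kawamata--Viehweg vanishing, $|K_W+\up A|$ separates the two points.
Finally, the pair $(W,\up A-A)$ is klt, so $v(\psi)+\bK(v)+A(v)>-1$.
Since $v(\psi)+\bK(v)$ is an integer, this is the required inequality.
\end{proof}

\subsection{}
\label{diagonal}
Let $k=\CC$. We measure the positivity of a b-divisor $M$ at the generic
point, in the manner of the successive minima of \cite{AI}. Let
$(\OOO,\fm)$ be the localization of the domain $K\otimes_\CC K$ at the
kernel of the multiplication map. This is a regular local ring of
dimension $n$, with residue field $K$ and $\fm/\fm^2=\Omega_{K/\CC}$.
For an integer $q\ge1$ and a real number $\tau>0$ put
\[
V_q=H^0(qM),\qquad
V_q(\tau)=\{s\in K\otimes V_q\mid \ord_\fm s\ge q\tau\}.
\]
Let $\fa_\tau=\fa_\tau(M)\subset\fm$ be the radical of the ideal generated
by all the $V_q(\tau)$, $q\ge1$. The function $d(\tau)=\dim\OOO/\fa_\tau$
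is non-decreasing. Put
\[
\varepsilon(M)=\sup\bigl(\{0\}\cup\{\tau\mid d(\tau)=0\}\bigr).
\]
Raising sections to powers and multiplying them by units $1\otimes\psi$,
we see that
\begin{equation}
\label{monotone}
\fa_{c\tau}(cM)=\fa_\tau(M)\ \text{ for $c\in\QQ_{>0}$},\qquad
\fa_\tau(M)\subset\fa_\tau(M')\ \text{ if $M\preceq M'$}.
\end{equation}
A very ample divisor has $\fa_1=\fm$. Hence $\varepsilon(M)>0$ whenever
$M\succeq B$ for a big Cartier b-divisor $B$.

\begin{lemma}
\label{seshadri}
Let $0<\tau<\varepsilon(M)$. Then on some model there is a nef
$\QQ$-divisor $A\le M$ with simple normal crossing support whose Seshadri
constant is at least $\tau$ on a dense open set.
\end{lemma}

\begin{proof}
Finitely many elements $s_i\in V_q(\tau)$ generate an $\fm$-primary ideal;
after taking powers we may use one $q$ for all of them. Put
$A=\frac1q\Mov V_q$, and choose a model $W$ on which $qA$ is free and has
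simple normal crossing support. On an open subset of $W\times W$ meeting
the diagonal, the $s_i$ vanish to order at least $q\tau$ along the diagonal
and have no other common zeros. So for general $x\in W$ the functions
$s_i(x,\cdot)$ give members of $|qA|$ of multiplicity at least $q\tau$ at
$x$, with $x$ as an isolated common point. A curve $C$ through $x$ meets
one of them properly, and so $A\cdot C\ge\tau\operatorname{mult}_xC$.
\end{proof}

The following lemma uses differentiation in the parameter direction, a
method due to Ein, K\"uchle and Lazarsfeld \cite{EKL}. For the principle
that a small Seshadri constant produces a fibration, see \cite{HK}.

\begin{lemma}
\label{balanced}
Let $f$ be primitive, and let $f^*M\preceq\Theta M$ for an integer
$\Theta\ge1$. Then every nef Cartier b-divisor $B\preceq M$ satisfies
\[
B^n\le\bigl(n\,\Theta^{n-1}\varepsilon(M)\bigr)^n.
\]
\end{lemma}

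\begin{proof}
Fix $\tau_0>\varepsilon(M)$ and put $a=\Theta^{n-1}\tau_0$. Let
$T_\tau\subset\operatorname{Der}_\CC K$ be the annihilator of the image of
$\fa_\tau$ in $\fm/\fm^2$. The common kernel of the derivations in $T_\tau$
is
\[
F_\tau=\{\psi\in K\mid 1\otimes\psi-\psi\otimes1\in\fa_\tau+\fm^2\}.
\]
It is a subfield of $K$, algebraically closed in $K$, and it decreases as
$\tau$ grows.

\emph{Step 1: $F_a=\CC$.}
The local homomorphism $\sigma\otimes\sigma$ of $\OOO$ maps
$\fa_{\Theta\tau}(M)$ into $\fa_{\Theta\tau}(f^*M)$, which lies in
$\fa_\tau(M)$ by \eqref{monotone}. Hence
$\sigma F_{\Theta\tau}\subset F_\tau$. For $\tau\ge\tau_0$ we have
$\fa_\tau\ne\fm$, so $T_\tau\ne0$ by Nakayama's lemma, and $F_\tau$ has
transcendence degree at most $n-1$. If $F_{\Theta\tau}$ has the same
transcendence degree, then it equals $F_\tau$. In that case $F_\tau$ is
$\sigma$-stable, and so $F_\tau=\CC$. Thus the transcendence degree drops
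along the sequence $\tau_0,\Theta\tau_0,\dots$ until it is zero.

\emph{Step 2: if $b>0$ and $\fp\supset\fa_b$ is a prime ideal of $\OOO$,
then}
\begin{equation}
\label{derive}
(1\otimes\xi)\,\fa_{a+b}\subset\fp\qquad\text{for all $\xi\in T_a$.}
\end{equation}
Let $\kappa$ be the residue field of $\OOO_\fp$, and let
$x,y\colon K\to\kappa$ be the embeddings of the first and second factors.
Let $(\OOO',\fm')$ be the localization of $\kappa\otimes_\CC K$ at the
kernel of $\ev\colon c\otimes\psi\mapsto c\,y(\psi)$. The maps $x\otimes1$
and $y\otimes1$ extend to local homomorphisms
\[
\iota\colon\OOO_\fp\to\OOO',\qquad \jmath\colon\OOO\to\OOO',
\]
and $\ev\circ\iota$ is the residue map. Up to localization, $\jmath$ is
the base change along the field extension $y$. Therefore the ideal
$\fa'=\jmath(\fa_a)\OOO'$ is radical, and the elements of
$\kappa\otimes V_q$ of order at least $qa$ are $\kappa$-linear combinations
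of elements of $\jmath(V_q(a))$.

Take $s\in V_q(a+b)$ and put $r=\up{qa}$. Let $\partial_1,\dots,\partial_n$
be the partial derivatives with respect to a transcendence basis, acting on
the \emph{first} factor of $K\otimes K$. They preserve $K\otimes V_q$ and
lower $\ord_\fm$ by at most one. So
$\partial^\alpha s\in V_q(b)\subset\fp$ for $|\alpha|<r$. The ring
$K\otimes K$ is a localization of a smooth algebra over its second factor,
and the $\partial_i$ form a basis of the relative derivations. By the
Zariski--Nagata theorem, $s\in\fp^r\OOO_\fp$. Hence
\[
\iota(s)\in(\kappa\otimes V_q)\cap\fm'^{\,r}\subset\fa'.
\]
Since $\fa'$ is radical, $\iota(\fa_{a+b})\subset\fa'$. For $\xi\in T_a$
the map $\ev\circ(1\otimes\xi)$ vanishes on $\fa'$, by the definition of
$T_a$ and the Leibniz rule. As $1\otimes\xi$ commutes with $\iota$, we
obtain \eqref{derive}.

\emph{Step 3: if $d(b)<n$, then $d(a+b)>d(b)$.}
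Suppose that $d(a+b)=d(b)$. Take a prime $\fp\supset\fa_b$ with
$\dim\OOO/\fp=d(b)$. Then $\fp\ne0$, and $\fp$ is a minimal prime of the
radical ideal $\fa_{a+b}$, so $\fa_{a+b}\OOO_\fp=\fp\OOO_\fp$. By
\eqref{derive}, the non-zero ideal $\fp\cap(K\otimes K)$ is stable under
$1\otimes T_a$. Choose in it a non-zero element
$\sum_{i=1}^l\phi_i\otimes\psi_i$ with $l$ minimal. The $\phi_i$ are
linearly independent over $\CC$, and we may assume that $\psi_1=1$.
Applying $1\otimes\xi$ gives a shorter sum, so $\xi\psi_i=0$ for all $i$
and all $\xi\in T_a$. By Step~1 the $\psi_i$ are constants. Our element is
then of the form $\phi\otimes1$, a unit. This is a contradiction.

Since $d(a)\ge1$, Step~3 gives $d(na)=n$. Thus $V_q(na)=0$ for all $q$, so
$K\otimes V_q$ embeds in $\OOO/\fm^{\up{qna}}$ and
\[
\dim V_q\le(qna)^n/n!+O(q^{n-1}).
\]
Hence $B^n\le(na)^n$. Now let $\tau_0$ tend to $\varepsilon(M)$.
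\end{proof}

\begin{lemma}
\label{family}
Fix $n$ and $d$. There are reduced affine $\QQ$-schemes $\bV$, $\bE$ of
finite type, morphisms $\alpha,\beta\colon\bE\to\bV$, a smooth projective
family $\mathcal X\to\bV$ with a relatively free and big line bundle
$\mathcal H$, and a family of dominant maps
$\alpha^*\mathcal X\dashrightarrow\beta^*\mathcal X$ over $\bE$, with the
following property. Up to birational conjugacy, every $d$-bounded twisted
map of dimension $n$ is the map attached to a point $z\in\bE(k)$ with
$\beta(z)=\sigma(\alpha(z))$.
\end{lemma}

\begin{proof}
The varieties $X$ and $X^\sigma$ have degree at most $d$, so we may take
them in $\PP^{d+n}$. Geometrically integral subvarieties of bounded degree
have finitely many Hilbert polynomials. Thus the $n$-folds of degree at
most $d$ in $\PP^{d+n}$ form a constructible subset of a Hilbert scheme of
finite type over $\QQ$. The same is true for the graphs of degree at most
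$d$ of dominant rational maps between them.

Cut the first set into finitely many affine locally closed pieces over
which the universal family has a simultaneous resolution. Let $\bV$ be
their disjoint union, $\mathcal X$ the resolved family, and $\mathcal H$
the pull-back of $\OOO(1)$. By Noetherian induction, cut the second set
into affine pieces over which the source and the target are given by
morphisms to $\bV$ and the graphs define a family of dominant maps. Let
$\bE$ be their disjoint union. Since $\bV(k)$ injects into the Hilbert
scheme, the point of $X^\sigma$ is the $\sigma$-conjugate of the point
of $X$.
\end{proof}

\section{Proof of Proposition~\ref{main1}. Corollaries}
Let $f$ be primitive, with a Laurent function $\varphi$. Put
\[
R=\CC[\varphi,\sigma\varphi,\sigma^2\varphi,\dots],\qquad
\Lambda=\down{\lambda_1(f)}+1,\qquad \Theta=2\Lambda-1.
\]
By primitivity, $R$ contains algebraically independent elements
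$\varphi_1,\dots,\varphi_n$.

\subsection{The adjoint b-divisors}
Call a divisorial valuation $v$ \textit{polar} if it is negative on some
element of $R$. Put $\bD(v)=1$ for polar $v$ and $\bD(v)=0$ otherwise.
As $\varphi$ is a Laurent function, each model has only finitely many polar
prime divisors, so $\bD$ is a b-divisor. If $v\circ\sigma=ew$ and $w$ is
polar, then $v$ is polar, because $\sigma R\subset R$. So \eqref{hurwitz}
gives $\dv(f^*\omega)+\bD\ge f^*(\bK+\bD)$, and therefore
\begin{equation}
\label{logram}
f^*(\bK+\bD)\preceq\bK+\bD.
\end{equation}

Let $H$ be the moving part of the span of $1,\varphi_1,\dots,\varphi_n$.
It is nef and big. All the $f^{j*}H$ are effective and vanish on non-polar
valuations. Hence the b-divisor $L$ of Lemma~\ref{average} has these two
properties as well. For rational $t>0$ put
\[
M_t=\bK+\bD+tL,\qquad t_0=\inf\{t\mid M_t\succeq0\}.
\]
The number $t_0$ is finite because $L$ is big. If $t>2t_0$, then
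$M_{t/2}\succeq0$, that is, $tL\preceq2M_t$. So $\varepsilon(M_t)>0$, and
by \eqref{logram}
\begin{equation}
\label{almost}
f^*M_t\preceq M_t+(\Lambda-1)\,tL\preceq\Theta M_t\qquad(t>2t_0).
\end{equation}

\begin{lemma}
\label{birational}
If $m$ is an integer with $m\,\varepsilon(M_t)>2n$, then $H^0((m+1)M_t)$
is birational.
\end{lemma}

\begin{proof}
Choose $\tau$ with $2n/m<\tau<\varepsilon(M_t)$, take $A\le M_t$ from
Lemma~\ref{seshadri}, and apply Lemma~\ref{adjoint}(ii) to $mA$. The number
$mM_t(v)$ is an integer unless $v$ is polar. Thus for every $v$
\[
\bK(v)+\up{mA(v)}\le\bK(v)+mM_t(v)+\bD(v)\le(m+1)M_t(v).
\]
So the birational space given by Lemma~\ref{adjoint} lies in
$H^0((m+1)M_t)$.
\end{proof}

\begin{lemma}
\label{scale}
There is a rational $t>2t_0$ such that $\varepsilon(M_t)\le4n$.
\end{lemma}

\begin{proof}
First let $t_0>0$, and take any rational $t\in(2t_0,3t_0)$. Suppose that
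$\varepsilon(M_t)>4n$. By Lemmas~\ref{seshadri} and \ref{adjoint}(i), there
is a divisor $A\le M_t$ on a model $W$ such that $K_W+\frac12A$ is big.
Then
\[
\tfrac32M_{t/3}=\bK+\bD+\tfrac12M_t\succeq0,
\]
although $t/3<t_0$.

Now let $t_0=0$, and suppose that $\varepsilon(M_t)>4n$ for all $t>0$. By
Lemma~\ref{birational}, all the spaces $H^0(2M_t)$ are birational. They
have finite dimension and shrink as $t\to0$. So for small $t$ they coincide
with their intersection $V=H^0(2(\bK+\bD))$, and $\dim V\ge2$. The
inequality preceding \eqref{logram} shows that pull-back of forms is an
injective linear endomorphism of $V\cdot\omega^{\otimes2}$. It has an
invariant plane. The ratio $\psi$ of two basis vectors of this plane is
non-constant, and $\sigma\psi\in\CC(\psi)$. Since $n\ge2$, this contradicts
primitivity.
\end{proof}

\subsection{End of the proof}
We balance the volume against the birationality index, as is done for
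pluricanonical systems in \cite{HMX}. Take $t$ from Lemma~\ref{scale} and
put
\[
M=M_t,\qquad \varepsilon=\varepsilon(M),\qquad m=\down{2n/\varepsilon}+1.
\]
Then $(m+1)\varepsilon\le2n+2\varepsilon\le10n$. By
Lemma~\ref{birational}, the space $H^0((m+1)M)$ is birational. Let $G$ be
its moving part. By \eqref{almost},
\[
G+f^*G\preceq2\Lambda(m+1)M.
\]
Lemma~\ref{balanced} now gives
\[
(G+f^*G)^n\le\bigl(2\Lambda(m+1)\,n\,\Theta^{n-1}\varepsilon\bigr)^n
\le\bigl(10n^2(2\Lambda)^n\bigr)^n.
\]
As $\Lambda\le2\lambda_1(f)$, Proposition~\ref{main1} follows.\qed

\begin{corollary}
\label{primitive}
For each $n$, the dynamical degrees of all primitive maps of dimension $n$
having a Laurent function form a well-ordered set.
\end{corollary}

\begin{proof}
The numbers $\lambda_0$ and $\lambda_n$ are integers. Suppose that
$\lambda_p(f_i)$ is strictly decreasing for some $0<p<n$. The sequence
$\lambda_0,\dots,\lambda_n$ is log-concave by the Khovanskii--Teissier
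inequalities, and $\lambda_n\ge1$. Hence
$\lambda_1^{n-p}\le\lambda_p^{n-1}$, and the $\lambda_1(f_i)$ are bounded.
By Proposition~\ref{main1}, the $f_i$ are $d$-bounded for a single $d$.

By Lemma~\ref{family}, after passing to a subsequence, they belong to one
family of dominant self-maps. Its base is an irreducible component of the
locus $\{\alpha=\beta\}$ in $\bE_\CC$. By Theorem~\ref{xie}, the subsets
$\{\lambda_p\le\lambda_p(f_i)\}$ of the base are closed. They form a
strictly decreasing chain, which is impossible.
\end{proof}

\begin{remark}
Proposition~\ref{main1} fails without a Laurent function. Multiplication
by $2$ on an abelian surface of Picard number one has $\lambda_1=4$. It is
primitive, since the base points of an invariant pencil would form a
non-empty finite set equal to its own preimage. But such surfaces do not
form a birationally bounded family.
\end{remark}

\section{Proof of the main theorem}
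It remains to deal with threefolds having an invariant fibration. This
leads to twisted maps of arbitrary surfaces. We study them through their
action on the Picard--Manin space, as in \cite{BFJ} and \cite{BC}.

\subsection{}
\label{norm}
Let $f$ be a twisted map with $n=2$. Put $\NNN=\varinjlim N^1(W)_\RR$,
where $W$ runs over the models. Fix a nef class $h\in\NNN$ with $h^2=1$.
By the Hodge index theorem,
\[
\|a\|^2=2(a\cdot h)^2-a^2
\]
defines a Euclidean norm on $\NNN$. We have $|a\cdot b|\le\|a\|\,\|b\|$,
and $\|a\|\le\sqrt2\,(a\cdot h)$ for nef $a$. The norms defined by two
classes $h$, $h'$ differ by a factor of at most $2(h\cdot h')$, as one
checks in the plane they span. Taking $h'=f^*h/\sqrt\delta$, we get
\begin{equation}
\label{operator}
f^*h\cdot h\le\|f^*\|\le2\,(f^*h\cdot h).
\end{equation}
Hence $\lambda_1(f)=\lim\|f^{m*}\|^{1/m}$. The Hodge index theorem also
gives $\lambda_1(f)\ge\sqrt\delta$.

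An estimate of the following type for birational maps appears in \cite{X1}.

\begin{lemma}
\label{ptolemy}
Let $H\in\NNN$ be nef and big, and put $d_m=f^{m*}H\cdot H$. Then
$\lambda_1(f)^m\ge d_{2m}/(4d_m)$ for all $m\ge1$.
\end{lemma}

\begin{proof}
Non-zero nef classes $a_1,\dots,a_4$ satisfy
\[
\sqrt{(a_1\cdot a_3)(a_2\cdot a_4)}\le
\sqrt{(a_1\cdot a_2)(a_3\cdot a_4)}+\sqrt{(a_1\cdot a_4)(a_2\cdot a_3)}.
\]
Indeed, by adding four new orthogonal negative directions we can make the
$a_i$ isotropic without changing their mutual products. Then
$a_i=c_i(1,z_i)$ with $c_i>0$ and Euclidean unit vectors $z_i$, and
$a_i\cdot a_j=\frac12c_ic_j|z_i-z_j|^2$. The claim becomes Ptolemy's
inequality.

Replacing $f$ by an iterate, we may assume that $m=1$. Put $u_j=\sqrt{d_j}$
and $\rho=u_2/u_1$. We must show that $\lambda_1(f)\ge\rho^2/4$, so we may
assume that $\rho^2\ge4\sqrt\delta$. The above inequality for $H$, $f^*H$,
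$f^{2*}H$, $f^{(j+1)*}H$ reads
\[
u_{j+1}\ge\rho\,u_j-\sqrt\delta\,u_{j-1}\qquad(j\ge2).
\]
By induction, $u_{j+1}\ge\frac12\rho\,u_j$ for all $j\ge1$.
\end{proof}

\begin{lemma}
\label{surface}
For every integer $\Lambda\ge2$ there are a number $d$ and a finite set
$\Sigma\subset\RR$ such that any twisted surface map $f$ with
$\lambda_1(f)<\Lambda$ is $d$-bounded or has $\lambda_1(f)\in\Sigma$.
\end{lemma}

\begin{proof}
Note that $\delta<\Lambda^2$.

\emph{Case 1: $f^*u=ru$ for an integral class $u\ne0$ with $u^2=0$.}
We may take $u$ indivisible, so $r$ is a non-zero integer. The operator
$f^*$ preserves the flag $\RR u\subset u^\perp\subset\NNN$. On the
successive quotients it acts as $r$, as a similarity of ratio
$\sqrt\delta$, and as $\delta/r$. Hence
$\lambda_1(f)=\max\{|r|,\delta/|r|\}$, which leaves finitely many values.

Recall that two orthogonal isotropic classes are proportional. From now on
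we assume that we are not in Case~1.

\emph{Case 2: the surface is not rational.}
The ruling of an irrational ruled surface is preserved by $f$, which puts
us in Case~1. So there is a model $X$ with $K_X$ nef. Since
$f^{m*}K_X\preceq\bK$, we have $0\le f^{m*}K_X\cdot K_X\le K_X^2$. If
$K_X^2>0$, then $\lambda_1(f)=1$. If $K_X^2=0$ and $K_X\not\equiv0$, we are
in Case~1.

Let $K_X\equiv0$, and resolve $f$ by a morphism $W\to X^\sigma$. Its
ramification divisor is numerically equivalent to $K_W$, hence is
exceptional over $X$. So $f$ contracts no curve of $X$, and $f^*$ preserves
the kernel of the push-forward $\NNN\to N^1(X)_\RR$. The induced operator
on $N^1(X)_\RR$ is an integer matrix of size at most $22$, and its spectral
radius is $\lambda_1(f)<\Lambda$. There are finitely many possibilities for
its characteristic polynomial.

\emph{Case 3: the surface is rational.}
Take $L$ as in Lemma~\ref{average}, on a model $W$. Let $t_0>0$ be the
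least number such that $K_W+t_0L$ is pseudo-effective, and fix a rational
$t\in(2t_0,3t_0)$. As $L$ is nef, the birational steps of any
$(K_W+sL)$-MMP with $s>0$ are contractions of $(-1)$-curves.

For $s=t$ the program ends with a smooth surface $Y$ on which
$P=K_Y+tL_Y$ is nef and big. Here $L_Y$ is the push-forward of $L$, and it
is nef. The b-divisor $\bK+tL-P$ is effective and exceptional over $Y$.
Since $K_W+\frac t2L$ is pseudo-effective and
$f^*P\preceq\bK+\Lambda tL$, we get
\[
tL_Y\cdot P=tL\cdot P\le2P^2,\qquad f^*P\cdot P\le2\Lambda P^2.
\]
Use the norm of \ref{norm} with $h=P/\sqrt{P^2}$. Then
\[
\|f^*\|\le4\Lambda,\qquad \|K_Y\|\le\|P\|+\|tL_Y\|\le4\sqrt{P^2}.
\]
If $P^2<1/(64\Lambda)$, the integers $K_Y^2$ and $K_Y\cdot f^*K_Y$ have
absolute value less than $1$, so both vanish. As $K_Y\not\equiv0$, this is
Case~1. Therefore $P^2\ge1/(64\Lambda)$.

For $s=t/3$ the program ends with $\PP^2$ or with a $\PP^1$-bundle over
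$\PP^1$. Let $C$ be the pull-back to $W$ of a line or of a fiber,
respectively. Then $(K_W+\frac t3L)\cdot C<0$, and so
\[
P\cdot C\le(K_W+tL)\cdot C<-2K_W\cdot C\le6.
\]
The divisor $B=C+f^*C$ is free on some model $W'$ over $W$, and
\[
\|B\|\le6\sqrt2\,(1+4\Lambda)/\sqrt{P^2}.
\]
If $B^2=0$, we are in Case~1 with $u=C$. So $1\le B^2\le\|B\|^2$.
It follows that both $\|B\|$ and $P^2$ are bounded above in terms of
$\Lambda$.

Being free and big, $B$ has Seshadri constant at least $1$ on a dense open
set. By Lemma~\ref{adjoint}(ii), $H^0(K_{W'}+5B)$ is birational. Its moving
part $G$ is nef, and $G\cdot h\le\sqrt{P^2}+5\|B\|$. Hence
$(G+f^*G)^2\le(1+4\Lambda)^2\|G\|^2$ is bounded in terms of $\Lambda$.
\end{proof}

\begin{lemma}
\label{twisted}
The set $\mathcal S$ of first dynamical degrees of all twisted surface
maps, over all algebraically closed fields of characteristic zero, is well
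ordered.
\end{lemma}

\begin{proof}
Suppose that $\lambda_1(f_i)$ strictly decreases to a limit $\mu$. By
Lemma~\ref{surface}, we may assume that all the $f_i$ are $d$-bounded. In
the notation of Lemma~\ref{family}, they are given by points
$z_i\in\bE(k_i)$.

Let $\bE_m\subset\bE^m$ be the closed subscheme of composable $m$-tuples.
Composition gives a family of dominant maps over $\bE_m$. Let $d_m$ be the
function on $\bE_m$ which sends a map $g$ of this family to
$g^*\mathcal H\cdot\mathcal H$. It is lower semicontinuous, because a limit
of graphs contains the graph of the limit map and $\mathcal H$ is nef.
Being integer-valued and bounded by its values at the generic points, it is
also constructible. The number $d_m(f_i)$ of Lemma~\ref{ptolemy}, for
$H=\mathcal H$, is its value at
$(z_i,\sigma_iz_i,\dots,\sigma_i^{m-1}z_i)$.

Embed $\bE$ as a closed subscheme of an affine space with coordinates $y$,
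and let $\QQ\{y\}=\QQ[y,\sigma y,\sigma^2y,\dots]$ be the ring of
difference polynomials. Let $\fp_i$ be the ideal of those vanishing at
$z_i$. Fix a non-principal ultrafilter on the set of indices, and let
``almost all'' refer to it. Put
\[
\fp=\{\Phi\in\QQ\{y\}\mid \Phi\in\fp_i\text{ for almost all }i\}.
\]
The ideals $\fp_i$ and $\fp$ are reflexive prime difference ideals, hence
perfect. By the Ritt--Raudenbush theorem \cite[Ch.~3]{Co}, every perfect
difference ideal of $\QQ\{y\}$ is the smallest perfect difference ideal
containing some finite set. So $\fp\subset\fp_{i_0}$ for some index $i_0$.

The ideal $\fp$ defines a scheme point of each $\bE_m$. Let $D_m$ be the
value of $d_m$ at it. Semicontinuity gives
\[
d_m(f_{i_0})\le D_m\qquad\text{for all $m$.}
\]
Constructibility gives, for each $m$, that $d_m(f_i)=D_m$ for almost
all~$i$. By Lemma~\ref{ptolemy}, $D_{2m}\le4\mu^mD_m$. Hence
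$D_{2^j}\le4^j\mu^{2^j-1}D_1$ for all $j$, and $\lambda_1(f_{i_0})\le\mu$.
This is impossible, as the sequence is strictly decreasing.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
For an endomorphism of an affine variety, any non-constant regular function
is a Laurent function. So (ii) is contained in Corollary~\ref{primitive}.

Let $f$ be an imprimitive map of a threefold. The algebraic closure in $K$
of a $\sigma$-stable subfield is again $\sigma$-stable, so
Theorem~\ref{product} applies. One of the maps $g$, $h$ acts on a curve and
the other on a surface. Their dynamical degrees are positive integers, with
the possible exception of $\lambda_1$ of the surface map. As
$1\in\mathcal S$, we get
\[
\AAA_3\subset\AAA_3^{\mathrm{pr}}\cup\bigcup_{l\ge1}l\,\mathcal S.
\]
A bounded interval meets only finitely many of the sets $l\,\mathcal S$.
So (i) follows from (ii) and Lemma~\ref{twisted}.\qed

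\begin{remark}
\label{cone}
Let $g$ be any dominant rational self-map in dimension $n-1$, and let
$\Lambda>\lambda_1(g)$ be an integer. Apply Lemma~\ref{average} to an ample
$H$ and replace $L$ by a multiple. Then $L$ is free and big, and there is a
non-zero $u\in H^0(\Lambda L-g^*L)$. The maps
\[
H^0(mL)\to H^0(\Lambda mL),\qquad \psi\mapsto u^m\,g^*\psi,
\]
define a dominant endomorphism $f$ of the affine $n$-fold
$\operatorname{Spec}\bigoplus_mH^0(mL)$. By Theorem~\ref{product} and
log-concavity, $\lambda_{p+1}(f)=\Lambda\lambda_p(g)$. As in
Corollary~\ref{primitive}, one $\Lambda$ serves for a whole decreasing
sequence of dynamical degrees. Hence $\DDD_{n-1}$ is well ordered if
$\AAA_n$ is.

Similarly, a quadratic Cremona transformation $g$ of $\PP^2$ lifts to a
homogeneous quadratic self-map $f$ of $\CC^3$ with
$\lambda_2(f)=2\lambda_1(g)\le4$. Since $\lambda_1(g)$ takes infinitely
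many values \cite{BK}, the set $\AAA_3$ has accumulation points.
\end{remark}

\end{document}
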